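# Beyond Elashvili's conjecture: centralizers, periodic contractions and jets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elashvili's conjecture says that every centralizer in a reductive Lie algebra has index equal to the rank. We prove a stronger theorem, using neither the classification of nilpotent orbits nor a computer. It holds in very good characteristic, bounds the codimension of every degeneracy locus, and contains the Panyushev–Yakimova conjecture on the index of periodic contractions. In characteristic zero we also prove the sharp version of Elashvili's statement for jets, which disproves a conjecture of Mathevet. Finally, we show that all fibres of a regular argument shift map on any adjoint orbit are Lagrangian.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge0$. The index of a Lie algebra $\mathfrak a$ is $\operatorname{ind}\mathfrak a=\min_{\xi\in\mathfrak a^*}\dim\mathfrak a^\xi$, where $\mathfrak a^\xi$ is the coadjoint stabilizer. Let $\mathfrak g$ be reductive of rank $\ell$.

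### 1.1. Known results

**Centralizers.** For $p=0$, Elashvili's equality $\operatorname{ind}\mathfrak g^x=\ell$ was proved by Yakimova [Y] in classical types, and by de Graaf [dG] by computer in exceptional types. Charbonnel and Moreau [CM] reduced it to rigid nilpotent orbits, which they treated using the classification and, for seven orbits, a computer. Yakimova's proof also covers classical types in good characteristic. In exceptional types, reduction modulo $p$ gives the equality for large $p$; I know of no earlier proof for all good $p$. In types A and C, the non-regular locus of $(\mathfrak g^x)^*$ is known to have codimension at least two [PPY].

**Periodic contractions.** Panyushev and Yakimova [PY2, Conjecture 3.1] conjectured that the contraction of $\mathfrak g$ attached to any automorphism of finite order has index $\ell$. They describe this as a generalization of Elashvili's conjecture. The cases proved or recalled in [PY2] include:

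- automorphisms of order at most three;
- gradings with a regular element in degree one;
- inner automorphisms of $\mathfrak{sl}_n$, and automorphisms of odd order of $\mathfrak{sp}_{2n}$;
- all automorphisms of $\mathfrak{so}_n$ and $G_2$.

**Jets.** Mathevet [Ma, Conjecture 1.11] proposed another generalization, to the algebras $\mathfrak g[t]/t^n$. He proved it for jets with regular or subregular constant term.

**Integrable systems.** By Bolsinov's criterion [Bol], Elashvili's equality says that the *generic* fibres of a suitable argument shift map on an orbit have half its dimension; see [CM, §2] and [PY1]. For every regular shift, the map is known to be complete on regular orbits [CRR] and equidimensional on $\mathfrak g$ itself [Mo].

### 1.2. New results

Throughout, $G$ is a product of general linear groups and of simply connected simple groups for which $p$ is zero or very good. Very good means $p\nmid n+1$ in type $A_n$, $p\ne2$ in all other types, also $p\ne3$ in exceptional types, and also $p\ne5$ in type $E_8$. Put $\mathfrak g=\operatorname{Lie}G$ and $\ell=\operatorname{rk}G$. For $p=0$ this gives every reductive Lie algebra. Fix a nondegenerate $G$-invariant symmetric form $\langle\,,\rangle$ on $\mathfrak g$.

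Let $\theta$ be an automorphism of $G$ preserving the form, with $\theta^m=1$ and $m$ invertible in $k$. Fix a primitive $m$-th root of unity $\zeta$, and let $\mathfrak g_i$ be the $\zeta^i$-eigenspace of $\theta$. The *periodic contraction* $\mathfrak g_{(0)}$ is the space $\mathfrak g_0\oplus\dots\oplus\mathfrak g_{m-1}$ with bracket
$$
[u,v]_{(0)}=\begin{cases}[u,v]&i+j<m,\\0&i+j\ge m,\end{cases}
\qquad u\in\mathfrak g_i,\ v\in\mathfrak g_j,\ 0\le i,j<m .
$$
For $x\in\mathfrak g_0$, consider its subalgebra
$$\mathfrak q_x=\mathfrak g_0^x\oplus\mathfrak g_1\oplus\dots\oplus\mathfrak g_{m-1}.$$
For $\xi\in\mathfrak q_x^*$, let $c(\xi)$ be the dimension of the radical of the alternating form
$$
b_\xi(u,v)=\xi([u,v]_{(0)})+\langle x,[u,v]\rangle,\qquad u,v\in\mathfrak q_x .
$$

**Theorem A.** *Let $x\in\mathfrak g_0$. Then $c(\xi)\in\ell+2\mathbb Z_{\ge0}$ for all $\xi$, and for all $j\ge0$,*
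$$
\operatorname{codim}\{\xi\in\mathfrak q_x^*: c(\xi)\ge\ell+2j\}\ \ge\ j .
$$
*In particular, $c(\xi)=\ell$ for generic $\xi$.*

The cases $m=1$ and $x=0$ give the following two statements.

**Corollary 1.** *For every $x\in\mathfrak g$ one has $\operatorname{ind}\mathfrak g^x=\ell$, and*
$$\operatorname{codim}\{\xi\in(\mathfrak g^x)^*:\dim(\mathfrak g^x)^\xi\ge\ell+2j\}\ge j\qquad(j\ge0).$$
*This includes all exceptional types in every good characteristic.*

The main theorem of [CM] is the case $p=0$, $j=1$.

The bound is attained for every $j$. Indeed, let $p=0$ and let $e$ be subregular nilpotent in $G_2$. Its centralizer is graded, with dimension three in degree $2$ and dimension one in degree $4$. It is nonabelian, since its index is $2$. So the functionals with four-dimensional stabilizer form a hyperplane. Now take $x=(e,\dots,e)$ in a product of $j$ copies of $G_2$.

**Corollary 2.** *One has $\operatorname{ind}\mathfrak g_{(0)}=\ell$, with the same codimension bounds. In particular, Conjecture 3.1 of [PY2] is true.*

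For the last assertion, split off the centre and use the Killing form.

For the remaining two theorems, let $p=0$.

For $\gamma\in\mathfrak g[[t]]$, the Smith normal form of $\operatorname{ad}\gamma$ has entries $t^{e_i}$ with $0\le e_i\le\infty$. At least $\ell$ exponents are infinite. Remove $\ell$ infinite ones, and let $\varepsilon(\gamma)$ be the largest remaining exponent (zero if none remains). The centralizer of $\gamma$ in $\mathfrak g[t]/t^r$ has dimension $\kappa_r=\sum_i\min(e_i,r)$. Hence
$$
\kappa_{r+1}-\kappa_r\ge\ell,\quad\text{with equality if and only if }\varepsilon(\gamma)\le r. \tag{1}
$$
A property holds for *general lifts* of an element of $\mathfrak g[t]/t^n$ if it holds for all lifts to $\mathfrak g[[t]]$ whose class modulo $t^{2n}$ lies in some dense open set of such classes.

For $\gamma=x+ty+\cdots$ one has $\kappa_2-\kappa_1=\dim(\mathfrak g^x)^\xi$, where $\xi=\langle y,\cdot\rangle$. So Elashvili's equality says that $\varepsilon\le1$ for general lifts of elements of $\mathfrak g[t]/t$.

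Mathevet's conjecture says that the minimum of $\kappa_{n'}-\kappa_n$ over the lifts of any element of $\mathfrak g[t]/t^n$ is $(n'-n)\ell$, for all $n'\ge n$. By (1) and the semicontinuity of $\kappa_{n+1}$, this is equivalent to $\varepsilon\le n$ for general lifts.

**Theorem B.** *Let $p=0$ and $n\ge1$. General lifts of any element of $\mathfrak g[t]/t^n$ satisfy $\varepsilon\le2n-1$. For $\mathfrak g=\mathfrak{gl}_{2n(n+1)}$ there is an element whose general lifts satisfy $\varepsilon=2n-1$. In particular, Mathevet's conjecture fails for every $n\ge2$.*

Let $f_1,\dots,f_\ell$ generate $k[\mathfrak g]^G$. For $a\in\mathfrak g$, the argument shift map $\Phi_a$ sends $z$ to the list of coefficients of the polynomials $f_i(z+ta)\in k[t]$.

**Theorem C.** *Let $p=0$, let $a$ be any regular element, and let $\mathbb O$ be any adjoint orbit. Every irreducible component of every nonempty fibre of $\Phi_a|_{\mathbb O}$ is Lagrangian in $\mathbb O$.*

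### 1.3. Sources of the ideas

Theorem A is proved by bounding the dimension of an affine Springer fibre from above and from below. The upper bound adapts the dimension count of Kazhdan and Lusztig for generic lifts of nilpotent elements [KL]. The lower bound compares a given lattice with a regular one, as in the dimension formula of [KL] and [Be]. A quasi-logarithm in the sense of [BR] lets us avoid any tameness assumption.

Sections 5–7 are independent of Sections 3–4. They rest on the classical isotropy of the intersection of an orbit with a Borel subalgebra [CG, §3.3]. Theorem C is analogous to the Lagrangian property of Hitchin fibres; see [BKV] and the references there.

## 2. Standard facts

Let $\bar G\subset GL(\mathfrak g)$ be the adjoint group. We write the adjoint action as $gy$.

**(F1)** The map $G\to\bar G$ is smooth, and every root has nonzero differential. The regular semisimple elements form the nonvanishing locus of a nonzero invariant polynomial $\Delta$. Their scheme-theoretic stabilizers in $G$ and $\bar G$ are maximal tori. Two of them with the same invariants are conjugate over an algebraically closed field. See [St2] and [Ri, §2].

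**(F2)** The fixed scheme of an automorphism of order invertible in $k$ on a smooth variety is smooth, and its tangent spaces are the fixed subspaces. The group $G_0=(G^\theta)^\circ$ is reductive with Lie algebra $\mathfrak g_0$. There are a $\theta$-stable Borel subgroup $B$ and a $\theta$-stable maximal torus $H\subset B$ [St1, §§7–8].

We write $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ accordingly, and put $\mathfrak b=\mathfrak h\oplus\mathfrak n$, $\mathfrak b^-=\mathfrak n^-\oplus\mathfrak h$ and $\ell_0=\operatorname{rk}G_0$.

**(F3)** (Kostant section; [Ko], [Ri, §3].) Let $e$ be a sum of nonzero simple root vectors, one for each simple root. Then $\operatorname{ad}e:\mathfrak n^-\to\mathfrak b^-$ is injective. Let $V$ be a complement to its image, graded by height. Then $e+V\to\mathfrak g/\!/G$ is an isomorphism, and $\mathfrak g=V\oplus[y,\mathfrak g]$ for all $y\in e+V$.

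**(F4)** There is a $G$-equivariant and $\theta$-equivariant morphism $\log:G\to\mathfrak g$ with $\log1=0$ and with identity differential at $1$.

To construct it, take a representation $\rho$ whose trace form on $\mathfrak g$ is nondegenerate [SS, I.5]. Project $\rho(g)-1$ orthogonally to $d\rho(\mathfrak g)\cong\mathfrak g$, as in [BR, §9.3]. Then average over $\theta$.

**(F5)** Every torsor under a torus over a Laurent series field over $k$ has a rational point [Se, Ch. X, §7].

In Sections 2–4 we fix $x\in\mathfrak g_0$ and put
$$d=\tfrac12(\dim\mathfrak g_0^x-\ell_0).$$
We recall the usual bound for Springer fibres, with a proof, since $p$ need not be very good for $G_0$.

**Lemma 2.1.** *For every parabolic subgroup $P_0\subset G_0$, the variety $\{gP_0:x\in g\operatorname{Lie}P_0\}$ has dimension at most $d$.*

*Proof.* Every element of $\operatorname{Lie}P_0$ lies in the Lie algebra of a Borel subgroup of $P_0$. So we may assume that $P_0$ is a Borel subgroup. Let $r$ be the dimension in question.

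Consider triples $(y,B',B'')$, where $B',B''$ are Borel subgroups of $G_0$ and $y\in G_0x\cap\operatorname{Lie}B'\cap\operatorname{Lie}B''$. They form a variety of dimension $\dim G_0x+2r$.

Fix $(B',B'')$ and a common maximal torus. The toral component of $y$ has finitely many possible values, because the eigenvalues of $y$ in a faithful representation are prescribed. So $y$ varies in dimension at most $\dim(B'\cap B'')-\ell_0$. There are finitely many $G_0$-orbits of pairs $(B',B'')$. Hence
$$\dim G_0x+2r\le\dim G_0-\ell_0 .$$
Finally, $\dim G_0-\dim G_0x\le\dim\mathfrak g_0^x$. ∎

## 3. Lattices and an upper bound

Put $F=k((t))$, $\mathcal O=k[[t]]$ and $\mathcal L=\mathfrak g(\mathcal O)$. Let $\sigma$ act on $\mathfrak g(F)$ by
$$\sigma(t^iu)=\zeta^{-i}t^i\theta(u),$$
and in the corresponding way on $G(F)$. It is semilinear for a generator of the Galois group of $F/F_0$, where $F_0=k((t^m))$. Taking $\sigma$-invariants is exact. Put
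$$
\mathfrak P=\mathcal L^\sigma=\prod_{i\ge0}t^i\mathfrak g_i,\qquad
\mathfrak P^+=(t\mathcal L)^\sigma=\prod_{i\ge1}t^i\mathfrak g_i .
$$

Let $\mathcal X$ be the set of lattices $g\mathcal L$ with $g\in\bar G(F)$. Each is a Lie subalgebra and is self-dual for $\langle\,,\rangle$. By the Cartan decomposition, $\mathcal X$ is the union of the countably many $G(\mathcal O)$-orbits of the lattices
$$
L_\lambda=\mathfrak h(\mathcal O)\oplus\bigoplus_\alpha t^{\langle\alpha,\lambda\rangle}\mathfrak g_\alpha(\mathcal O).
$$
Here $\alpha$ runs over the roots and $\lambda$ is a cocharacter of the adjoint torus. For large $N$, a given orbit is a smooth locally closed subvariety of a Grassmannian of $t^{-N}\mathcal L/t^N\mathcal L$. The action on it factors through the algebraic group $G(\mathcal O/t^{2N})$.

Every $L\in\mathcal X$ has the following two properties.

(a) The orbit map identifies the tangent space to the orbit at $L$ with $\mathcal L/(\mathcal L\cap L)$.

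(b) The image of $\mathcal L\cap L$ in $\mathfrak g=\mathcal L/t\mathcal L$ is the Lie algebra $\mathfrak p(L)$ of a unique parabolic subgroup $P(L)$.

It suffices to check these for $L=L_\lambda$, where (b) is clear. For (a), suppose $u\in\mathcal L$ and $[u,L]\subset L$. Bracketing with $\mathfrak h$ gives $u\in L$, since roots have nonzero differentials. Conversely, $\mathcal L\cap L$ is spanned by the Lie algebras of $H(\mathcal O)$ and of subgroups of root groups that stabilize $L$.

By (F2) and (a), the $\sigma$-fixed locus in an orbit is smooth, with tangent space $\mathfrak P/(\mathfrak P\cap L)$ at $L$. Call its connected components *strata*. There are countably many strata. The group $\mathcal K=(G(\mathcal O/t^{2N})^\sigma)^\circ$ has the image of $\mathfrak P$ as its Lie algebra. Thus all its orbits in the fixed locus are open, and each stratum is a single $\mathcal K$-orbit.

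For a stratum $Y$ and $\gamma\in\mathfrak P$, define the closed subscheme
$$Y_\gamma=\{L\in Y:\gamma\in L\}.$$
For large $N$ it depends only on $\gamma$ modulo $t^N$. Let $A_N$ be the image of $x+\mathfrak P^+$ in $\mathcal L/t^N\mathcal L$. It is an affine space.

**Proposition 3.1.** *For each stratum $Y$ and all large $N$, the constructible set $\{\gamma\in A_N:\dim Y_\gamma\ge d+j\}$ has codimension at least $j$ in $A_N$.*

*Proof.* Fix a point of $Y$ and let $P$ be its parabolic subgroup, which is $\theta$-stable. By (F2), all $G_0$-orbits on $(G/P)^\theta$ are open, hence closed. So $P_0=P\cap G_0$ is parabolic in $G_0$, with Lie algebra $\operatorname{Lie}P\cap\mathfrak g_0$. The rule $L\mapsto P(L)\cap G_0$ gives a $\mathcal K$-equivariant surjection $Y\to G_0/P_0$. Its fibres have dimension
$$r=\dim Y-\dim G_0/P_0 .$$

Consider $I=\{(L,\gamma)\in Y\times A_N:\gamma\in L\}$. The image of $\mathfrak P\cap L$ in $\mathfrak g_0$ is $\mathfrak p(L)\cap\mathfrak g_0$. So the fibre of $I$ over $L$ is nonempty exactly when $x\in\mathfrak p(L)$. By Lemma 2.1, these $L$ form a variety of dimension at most $d+r$.

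A nonempty fibre is an affine subspace of $A_N$ of codimension
$$
\dim\frac{\mathfrak P^+}{\mathfrak P^+\cap L}
=\dim\frac{\mathfrak P}{\mathfrak P\cap L}-\dim\frac{\mathfrak g_0}{\mathfrak p(L)\cap\mathfrak g_0}=r .
$$
Therefore $\dim I\le\dim A_N+d$. Projecting $I$ to $A_N$ gives the assertion. ∎

## 4. A lower bound and the proof of Theorem A

For $\gamma=x+\sum_{i\ge1}t^i\gamma_i\in x+\mathfrak P^+$, put
$$\xi_\gamma=\langle\gamma_1+\dots+\gamma_m,\cdot\rangle|_{\mathfrak q_x}.$$
The map $\gamma\mapsto\xi_\gamma$ is an affine surjection onto $\mathfrak q_x^*$.

**Proposition 4.1.** *Let $\gamma\in x+\mathfrak P^+$ be regular semisimple in $\mathfrak g(F)$, and put $c=c(\xi_\gamma)$. Then $c\ge\ell$, and some stratum $Y$ satisfies*
$$\dim Y_\gamma\ge d+\tfrac12(c-\ell).$$

*Proof.* Let $\mathfrak t$ and $\mathfrak m$ be the kernel and image of $\operatorname{ad}\gamma$ on $\mathfrak g(F)$. Then $\mathfrak g(F)=\mathfrak t\oplus\mathfrak m$ is an orthogonal $\sigma$-stable decomposition.

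For $\sigma$-stable $\mathcal O$-lattices $M,M'$ in the same $F$-space, define
$$
[M:M']=\dim_k\bigl(M/(M\cap M')\bigr)^\sigma-\dim_k\bigl(M'/(M\cap M')\bigr)^\sigma .
$$
This index is additive. For a lattice $M$ in $\mathfrak t$, write $M^\vee$ for its dual lattice in $\mathfrak t$. If $M'\subset M$, the constant term of $\langle\,,\rangle$ is a perfect $\sigma$-invariant pairing between $tM/tM'$ and $M'^\vee/M^\vee$. By additivity,
$$[M'^\vee:M^\vee]=[tM:tM'] \tag{2}$$
for all $\sigma$-stable lattices $M,M'$ in $\mathfrak t$.

For a $\sigma$-stable $L\in\mathcal X$ containing $\gamma$, put
$$
\Lambda_L=L\cap\mathfrak t,\qquad s(L)=[\Lambda_L:t\Lambda_L],\qquad \tau(L)=[L\cap\mathfrak m:[\gamma,L]] .
$$

**Step 1. For any two such lattices $L,L'$,**
$$
\tau(L)+s(L)-\tau(L')-s(L')=2[\Lambda_L:\Lambda_{L'}]. \tag{3}
$$

Let $L_{\mathfrak t}$ and $L_{\mathfrak m}$ be the projections of $L$ to $\mathfrak t$ and $\mathfrak m$. Self-duality of $L$ gives $L_{\mathfrak t}=\Lambda_L^\vee$. The projections induce $\sigma$-equivariant isomorphisms
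$$
L_{\mathfrak m}/(L\cap\mathfrak m)\cong L/\bigl(\Lambda_L\oplus(L\cap\mathfrak m)\bigr)\cong\Lambda_L^\vee/\Lambda_L .
$$
Since $[\gamma,L]=[\gamma,L_{\mathfrak m}]$, we get
$$\tau(L)=[L_{\mathfrak m}:[\gamma,L_{\mathfrak m}]]-[\Lambda_L^\vee:\Lambda_L].$$
The first term is independent of $L$, because $\operatorname{ad}\gamma$ is an automorphism of $\mathfrak m$ commuting with $\sigma$. Hence
$$\tau(L)-\tau(L')=[\Lambda_{L'}^\vee:\Lambda_L^\vee]+[\Lambda_L:\Lambda_{L'}].$$
By (2), the first summand is
$$[t\Lambda_L:t\Lambda_{L'}]=-s(L)+[\Lambda_L:\Lambda_{L'}]+s(L').$$
This proves (3).

**Step 2. There is such a lattice $L'$ with $\tau(L')=0$ and $s(L')\le\ell_0$.**

Choose simple root vectors for $(B,H)$ and let $e$ be their sum. There is an element $h$ of the adjoint torus such that $\theta'=\theta h$ permutes these vectors. Then $\theta'^m$ lies in the adjoint torus and fixes the simple root vectors, so $\theta'^m=1$. Choose $V$ in (F3) to be $\theta'$-stable, and put $\sigma'=\sigma h$.

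Let $\gamma'\in e+V\otimes\mathcal O$ be the unique element with the same invariants as $\gamma$. The element $\sigma'\gamma'$ also lies in $e+V\otimes\mathcal O$, and has the same invariants as $\sigma\gamma=\gamma$. So $\sigma'\gamma'=\gamma'$.

By (F1), the transporter $\{g\in\bar G_F:g\gamma'=\gamma\}$ is a torsor under the stabilizer torus of $\gamma$. The maps $g\mapsto\sigma g\sigma'^{-1}$ on the torsor and $g\mapsto\sigma g\sigma^{-1}$ on the torus are compatible descent data for $F/F_0$. By (F5), the descended torsor has an $F_0$-point. Thus there is $g\in\bar G(F)$ with
$$g\gamma'=\gamma,\qquad \sigma g=g\sigma'.$$
The lattice $L'=g\mathcal L$ is $\sigma$-stable and contains $\gamma$.

Put $y=\gamma'(0)\in e+V$. Both $\operatorname{ad}y$ and $\operatorname{ad}\gamma'$ have corank $\ell$. So $\mathcal L/[\gamma',\mathcal L]$ is torsion-free, and $\tau(L')=0$. Moreover, there are isomorphisms
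$$\Lambda_{L'}/t\Lambda_{L'}\cong\mathfrak g^y\cong(\mathfrak g/[y,\mathfrak g])^*\cong V^*,$$
under which $\sigma$ corresponds to $\theta'$. Therefore
$$
s(L')=\dim V^{\theta'}=\dim(\mathfrak b^-)^{\theta'}-\dim(\mathfrak n^-)^{\theta'}=\dim\mathfrak h^\theta\le\ell_0 .
$$

**Step 3. One has $c\ge\ell$ and**
$$\tau(\mathcal L)+s(\mathcal L)\ge\dim\mathfrak g_0^x+c-\ell. \tag{4}$$

The modules $\mathcal L\cap\mathfrak m$ and $\Lambda_{\mathcal L}$ are saturated in $\mathcal L$, mutually orthogonal, and of complementary ranks. Their images in $\mathfrak g$ are therefore $\theta$-stable and are each other's orthogonal complements. So the image of $\mathfrak P\cap\mathfrak m$ in $\mathfrak g_0$ has codimension $s(\mathcal L)$.

The image of $[\gamma,\mathfrak P]$ in $\mathfrak g_0$ is $[x,\mathfrak g_0]$. Also $[\gamma,\mathfrak P]\cap\mathfrak P^+=[\gamma,\mathfrak P_x]$, where $\mathfrak P_x=\mathfrak g_0^x+\mathfrak P^+$. It follows that
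$$
\tau(\mathcal L)=\dim\mathfrak g_0^x-s(\mathcal L)+\dim\frac{\mathfrak P^+\cap\mathfrak m}{[\gamma,\mathfrak P_x]} . \tag{5}
$$

We estimate the last term by passing to $Q=\mathfrak P^+/t^m\mathfrak P^+$. By Galois descent, $\mathfrak P^+\cap\mathfrak m$ is a saturated $k[[t^m]]$-submodule of $\mathfrak P^+$ of corank $\ell$. Its image in $Q$ thus has codimension $\ell$.

For $u=\sum_{i=0}^{m-1}u_i\in\mathfrak g_{(0)}$, write $\tilde u=\sum t^iu_i$. The coefficient of $t^m$ in $\langle\cdot,\tilde u\rangle$ identifies $Q$ with $\mathfrak g_{(0)}^*$. We have $\mathfrak P_x=\tilde{\mathfrak q}_x\oplus t^m\mathfrak P$. The image of $[\gamma,t^m\mathfrak P]$ in $Q$ is $t^m[x,\mathfrak g_0]$, which is the annihilator of $\mathfrak q_x$. For $u,v\in\mathfrak q_x$, the coefficient of $t^m$ in $\langle[\gamma,\tilde u],\tilde v\rangle$ is
$$
\sum_{i+j<m}\langle\gamma_{m-i-j},[u_i,v_j]\rangle+\sum_{i+j=m}\langle x,[u_i,v_j]\rangle=b_{\xi_\gamma}(u,v).
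$$
Here we used $\langle x,[u_0,v_0]\rangle=0$.

So the image of $[\gamma,\mathfrak P_x]$ in $Q$ has codimension exactly $c$. It lies in the image of $\mathfrak P^+\cap\mathfrak m$. Hence $c\ge\ell$, and the last term of (5) is at least $c-\ell$. This proves (4).

**Step 4. The stratum $Y$ containing $L'$ satisfies $\dim Y_\gamma\ge[\Lambda_{\mathcal L}:\Lambda_{L'}]$.**

Choose $u_1,\dots,u_r\in\mathfrak P\cap\mathfrak t$ forming a $k$-basis modulo $\mathfrak P\cap\mathfrak t\cap L'$. Then $r\ge[\Lambda_{\mathcal L}:\Lambda_{L'}]$. Put $R=k[[z_1,\dots,z_r]]$.

The map $\log$ is étale at $1$. So there is a unique $g\in G(R[[t]])$, congruent to $1$ modulo the maximal ideal, with
$$\log g=\sum z_iu_i .$$
By uniqueness, $g$ is $\sigma$-fixed. Also $g\equiv1+\sum z_iu_i$ modulo $(z)^2$.

We claim that $g\gamma=\gamma$. Let $T\subset G_F$ be the stabilizer torus of $\gamma$. By equivariance, $\log$ maps $T$ into $\mathfrak g_F^T=\mathfrak t$, and this restriction is étale at $1$. So $\sum z_iu_i=\log g'$ for some $g'\in T(F[[z_1,\dots,z_r]])$ congruent to $1$ modulo $(z)$. Since $R[[t]]\subset F[[z_1,\dots,z_r]]$, uniqueness over the larger ring gives $g=g'$. This proves the claim.

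Thus $gL'$ is a $\sigma$-fixed $R$-point of the orbit of $L'$, it specializes to $L'$, and it contains $\gamma$. It defines a morphism $\operatorname{Spec}R\to Y_\gamma$. The tangent map sends $\partial/\partial z_i$ to the class of $u_i$ in $\mathfrak P/(\mathfrak P\cap L')$, so it is injective. Consequently the completed local ring of $Y_\gamma$ at $L'$ surjects onto $R$, and $\dim Y_\gamma\ge r$.

Combining the four steps gives
$$2\dim Y_\gamma\ge\dim\mathfrak g_0^x+c-\ell-\ell_0=2d+c-\ell .\qquad∎$$

**Proof of Theorem A.** The assertions are unaffected by extending $k$, so assume that $k$ is uncountable.

Every fibre of $\gamma\mapsto\xi_\gamma$ contains a coset of $t^m\mathfrak P^+$. This module is the $k[[t^m]]$-span of an $F$-basis of $\mathfrak g(F)$, so it is Zariski dense. Hence every fibre contains a regular semisimple element, and $c(\xi)\ge\ell$ by Proposition 4.1.

Alternating forms have even rank. Applying this to $b_\xi$ and to $\langle x,[\cdot,\cdot]\rangle$ on $\mathfrak g_0$ gives
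$$c(\xi)\equiv\dim\mathfrak q_x\equiv\dim\mathfrak g\equiv\ell\pmod2 .$$

Suppose that the closed set $\{c\ge\ell+2j\}$ has an irreducible component $Z$ of codimension less than $j$. For $N>m$, its preimage $Z_N\subset A_N$ is irreducible of the same codimension. Its preimage $\tilde Z\subset x+\mathfrak P^+$ is isomorphic to $Z\times k^{\mathbb N}$, with coordinate ring the domain $\bigcup_Nk[Z_N]$.

By Proposition 3.1, for each stratum $Y$ this ring has a nonzero element $f_Y$ such that
$$f_Y(\gamma)\ne0\ \Longrightarrow\ \dim Y_\gamma<d+j .$$
Some coefficient $f$ of the power series $\Delta(\gamma)$ is also nonzero on $\tilde Z$.

There is a point $\gamma\in\tilde Z$ at which none of these countably many functions vanishes. Indeed, $Z$ and the functions are defined over a countable algebraically closed subfield $k_0$. The function field of $\tilde Z$ over $k_0$ is countable, so it embeds in $k$ over $k_0$, and this embedding gives the point.

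This $\gamma$ is regular semisimple, satisfies $c(\xi_\gamma)\ge\ell+2j$, and has $\dim Y_\gamma<d+j$ for all $Y$. This contradicts Proposition 4.1. ∎

## 5. Specializing the Kirillov–Kostant form

From now on $p=0$, and $\theta$ plays no role.

Let $E\supset k$ be a field with two $k$-derivations $D_1,D_2$. They extend uniquely to $\bar E$. Their common constants in $\bar E$ form an algebraically closed field $C$. Call $y\in\mathfrak g(E)$ *isospectral* if $f(y)\in C$ for every $f\in k[\mathfrak g]^G$.

Each fibre of $\mathfrak g\to\mathfrak g/\!/G$ is a finite union of orbits. So an isospectral $y$ is $G(\bar E)$-conjugate to an element of $\mathfrak b(C)$. Differentiating shows that the linear equations
$$D_iy=[u_i,y]\qquad(i=1,2)$$
have solutions over $\bar E$, hence over $E$. Conversely, these equations imply that $y$ is isospectral. Define
$$\omega(y)=\langle y,[u_1,u_2]\rangle\in E .$$
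This does not depend on the choice of the $u_i$. It is the Kirillov–Kostant form evaluated on $D_1y$ and $D_2y$.

**Lemma 5.1.** *Let $y=g\beta$ be isospectral, with $g\in G(E)$ and $\beta\in\mathfrak b(E)$. Put $a_i=g^{-1}D_ig\in\mathfrak g(E)$. Then*
$$
\omega(y)=\langle\beta,[a_1,a_2]\rangle-\langle D_1\beta,a_2\rangle+\langle D_2\beta,a_1\rangle . \tag{6}
$$

*Proof.* We may assume $E=\bar E$. First allow any isospectral $\beta\in\mathfrak g(E)$. We have $D_iy=g(D_i\beta+[a_i,\beta])$. So $D_i\beta=[w_i,\beta]$ with $w_i=g^{-1}u_i-a_i$. Expanding
$$\omega(y)=\langle\beta,[w_1+a_1,w_2+a_2]\rangle$$
shows that the right side of (6) equals $\omega(g\beta)-\omega(\beta)$. It remains to prove that $\omega(\beta)=0$ for isospectral $\beta\in\mathfrak b(E)$.

The formula just obtained shows that $\omega$ is invariant under $G(k)$. It also shows that $\omega$ is invariant under $B(E)$ on isospectral elements $\beta$ of $\mathfrak b(E)$. Indeed, the $\mathfrak h$-component of $\beta$ is algebraic over $C$, hence constant, so $D_i\beta\in\mathfrak n(E)$. For $g\in B(E)$ we have $a_i\in\mathfrak b(E)$, and all three terms vanish because $\mathfrak n\perp\mathfrak b$.

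By the Bruhat decomposition, we can write $\beta=b_1\dot wb_2y_0$ with $y_0\in\mathfrak b(C)$, $b_1,b_2\in B(E)$ and $\dot w\in G(k)$. The four elements
$$y_0,\qquad b_2y_0,\qquad\dot wb_2y_0=b_1^{-1}\beta,\qquad\beta$$
all lie in $\mathfrak b(E)$. Hence $\omega(\beta)=\omega(y_0)=0$. ∎

**Lemma 5.2.** *Let $K\supset k$ be algebraically closed, with two $k$-derivations extended coefficientwise to $K((t))$. If $\gamma\in\mathfrak g(K[[t]])$ is isospectral, then so is $\gamma(0)$, and*
$$\omega(\gamma)\in K[[t]],\qquad\omega(\gamma)|_{t=0}=\omega(\gamma(0)).$$

*Proof.* The first assertion is clear. By Puiseux's theorem, $\gamma$ lies in a Borel subalgebra defined over some $K((t^{1/r}))$. Put $R=K[[t^{1/r}]]$. The variety $G/B$ is proper and $G\to G/B$ is locally trivial. So $\gamma=g\beta$ with $g\in G(R)$ and $\beta\in\mathfrak b(R)$.

The derivations preserve $R$ and commute with evaluation at $0$. Thus the right side of (6) lies in $R$. Its value at $0$ is the right side of (6) for $\gamma(0)=g(0)\beta(0)$. ∎

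## 6. Proof of Theorem B

### The upper bound

Represent the given jet by $x\in\mathfrak g[t]$ of degree less than $n$. Consider the universal lift
$$\gamma=x+\sum_{i\ge n}t^iy_i ,$$
where the coordinates of the $y_i$ are independent indeterminates. Let $K$ be an algebraic closure of the field they generate over $k$. Then $\gamma$ is regular semisimple over $K((t))$, so $\varepsilon=\varepsilon(\gamma)$ is finite. We may assume $\varepsilon>0$.

A derivation can take arbitrary values on the indeterminates. Hence every element of $t^n\mathfrak g(K[[t]])$ equals $D\gamma$ for some $k$-derivation $D$ of $K$.

An alternating form over a discrete valuation ring is an orthogonal sum of a zero form and of hyperbolic planes scaled by powers of the uniformizer. Apply this to $\langle\gamma,[\cdot,\cdot]\rangle$. The largest scale is $t^\varepsilon$. So there are $v_1,v_2\in\mathfrak g(K[[t]])$ with
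$$[v_i,\gamma]\in t^\varepsilon\mathfrak g(K[[t]]),\qquad\langle\gamma,[v_1,v_2]\rangle=t^\varepsilon .$$

Choose derivations with $D_i\gamma=[t^{n-\varepsilon}v_i,\gamma]$. Then $\gamma$ is isospectral and
$$\omega(\gamma)=t^{2n-\varepsilon}.$$
Since $\gamma(0)\in\mathfrak g(k)$, we have $\omega(\gamma(0))=0$. Lemma 5.2 gives $2n-\varepsilon\ge1$.

By (1), $\kappa_{2n}-\kappa_{2n-1}=\ell$ for the universal lift. Both dimensions take their generic values on a dense open set of lifts modulo $t^{2n}$. Hence general lifts satisfy $\varepsilon\le2n-1$.

For $n=1$, this is a second classification-free proof of Elashvili's conjecture.

### Sharpness

Put $q=2n+2$ and $\mathfrak g=\mathfrak{gl}(k^n\otimes k^q)$, with the trace form. Thus $\ell=nq$. Let $J=\sum_{i<n}E_{i+1,i}\in\mathfrak{gl}_n$. Let $h=\sum_ah_a\otimes E_{aa}$ be a diagonal matrix with distinct entries. Put
$$y_0=J\otimes1+h,\qquad U=E_{1n}\otimes\mathfrak{gl}_q .$$
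The matrix $y_0$ is regular semisimple.

For regular semisimple $y\in\mathfrak g$, let $\Omega_y$ be the Kirillov–Kostant form on $[y,\mathfrak g]$, extended to $\mathfrak g$ with radical $\mathfrak g^y$. It depends regularly on $y$.

**Claim.** *For general $h$, the rank of $\Omega_{y_0}|_U$ is at least $q(q-1)$, which exceeds $2\ell$.*

For $a\ne b$, the operator $\operatorname{ad}y_0$ acts on $\mathfrak{gl}_n\otimes E_{ab}$ by the invertible map
$$S_{ab}(X)=(J+h_a)X-X(J+h_b).$$
Among the standard basis vectors of $U$, the vector $E_{1n}\otimes E_{ab}$ can therefore pair nontrivially only with $E_{1n}\otimes E_{ba}$. Up to sign, that pairing is $\operatorname{tr}\bigl(E_{1n}S_{ab}^{-1}(E_{1n})\bigr)$.

This rational function of $h_a,h_b$ is nonzero. Indeed, if $h_a,h_b$ are scalars with difference $\mu\ne0$, then $S_{ab}=\mu+\operatorname{ad}J$, and the value is $\pm\binom{2n-2}{n-1}\mu^{1-2n}$. This proves the claim.

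Fix such an $h$, and consider the jet
$$x=J\otimes1+th\pmod{t^n}.$$
Put $\delta=\operatorname{diag}(t^{-1},\dots,t^{-n})\otimes1$. Conjugation by $\delta$ multiplies $E_{ij}\otimes X$ by $t^{j-i}$. For a lift $\gamma=J\otimes1+th+t^n\sum E_{ij}\otimes w_{ij}$, with $w_{ij}\in\mathfrak{gl}_q(\mathcal O)$, set
$$
y=t^{-1}\delta^{-1}\gamma\delta=y_0+\sum_{i,j}t^{\,n-1-j+i}E_{ij}\otimes w_{ij}\in\mathcal L .
$$
Then $y(0)=y_0+E_{1n}\otimes w_{1n}(0)$. So for general lifts, $y(0)$ is regular semisimple and $\Omega_{y(0)}|_U$ has rank greater than $2\ell$.

For such a lift, $\mathcal L=\mathcal L^y\oplus[y,\mathcal L]$, with $\mathcal L^y$ free of rank $\ell$. Hence $(U\otimes\mathcal O)\cap[y,\mathcal L]$ is a direct summand of $U\otimes\mathcal O$ of corank at most $\ell$. Its reduction modulo $t$ has codimension at most $\ell$ in $U$, so it is not isotropic for $\Omega_{y(0)}$. We obtain $u_1,u_2\in\mathcal L$ with
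$$[u_i,y]\in U\otimes\mathcal O,\qquad\langle y,[u_1,u_2]\rangle\in\mathcal O^\times .$$
Putting $v_i=\delta u_i\delta^{-1}$ gives
$$[v_i,\gamma]\in t^n\mathcal L,\qquad\langle\gamma,[v_1,v_2]\rangle\in t\mathcal O^\times .$$

Let $\varepsilon=\varepsilon(\gamma)$. Then $t^\varepsilon$ kills the torsion of $\mathcal L/[\gamma,\mathcal L]$. So after adding to $v_2$ an element commuting with $\gamma$, we may assume $v_2\in t^{n-\varepsilon}\mathcal L$. It follows that
$$\langle\gamma,[v_1,v_2]\rangle=\langle[\gamma,v_1],v_2\rangle\in t^{2n-\varepsilon}\mathcal O .$$
Thus $\varepsilon\ge2n-1$. Together with the upper bound, this proves Theorem B. ∎

## 7. Proof of Theorem C

Let $Z$ be an irreducible component of a fibre of $\Phi_a|_{\mathbb O}$, with its reduced structure. The components of $\Phi_a$ Poisson-commute [MF]. So the differential of $\Phi_a|_{\mathbb O}$ has rank at most $\frac12\dim\mathbb O$, and the image has at most that dimension. Hence $\dim Z\ge\frac12\dim\mathbb O$. It remains to show that $Z$ is isotropic.

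Let $K$ be an algebraic closure of $k(Z)$, and let $z\in\mathfrak g(K)$ be the generic point of $Z$. The tangent space to $Z$ at $z$ consists of the vectors $Dz$, for $k$-derivations $D$ of $K$. So we must prove $\omega(z)=0$ for any two such derivations $D_1,D_2$.

Extend them to $K(t)$ by $D_it=0$, and put $\gamma=z+ta$. Since $\Phi_a$ is constant on $Z$, the invariants of $\gamma$ lie in $k[t]$. Thus $\gamma$ is isospectral. It is regular over $K(t)$, because $a$ is regular. We examine the rational function $\omega(\gamma)\in K(t)$ at each point of $\mathbb P^1(K)$.

*At $t_0\in k$* it has no pole, by Lemma 5.2 applied to the parameter $t-t_0$.

*At $t_0\in K\setminus k$*, put $R=K[[t-t_0]]$. The derivations extend continuously to $R$. Since $t_0$ is transcendental over $k$, we have $k(t)\subset R$. By Hensel's lemma, $R$ contains an algebraic closure of $k(t)$. So all points of $\mathfrak h$ with the same invariants as $\gamma$ are defined over $R$.

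The Grothendieck–Springer square is Cartesian over the regular locus [Ri, §3.5]. Thus each such point determines a Borel subalgebra containing $\gamma$ and defined over $\operatorname{Frac}R$. As in Lemma 5.2, we get $\gamma=g\beta$ with $g\in G(R)$ and $\beta\in\mathfrak b(R)$. Formula (6) gives $\omega(\gamma)\in R$.

*At infinity*, put $s=1/t$ and $y=s\gamma=a+sz$. Since $a$ is regular, $\operatorname{ad}y$ has torsion-free cokernel on $\mathfrak g(K[[s]])$. The elements $D_iy$ are divisible by $s$. So we can solve $D_iy=[u_i,y]$ with $u_i\in s\,\mathfrak g(K[[s]])$. Therefore
$$\omega(\gamma)=s^{-1}\langle y,[u_1,u_2]\rangle\in sK[[s]].$$

The function $\omega(\gamma)$ has no poles and vanishes at infinity, so it is zero. Lemma 5.2 at $t=0$ now gives $\omega(z)=0$. ∎
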